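\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\Sht}{Sht}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\Gs}{\mathcal{G}}
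\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ks}{\mathcal{K}}
\newcommand{\Ms}{\mathcal{M}}
\newcommand{\Ns}{\mathcal{N}}
\newcommand{\Ys}{\mathcal{Y}}
\newcommand{\ga}{\mathfrak{g}}
\newcommand{\Gmh}{\widehat{\G}_m}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\et}{\mathrm{\acute{e}t}}

\title[Analytic $p$-divisible groups in arbitrary characteristic]{Dieudonn\'e theory for analytic $p$-divisible groups in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify analytic $p$-divisible groups over an arbitrary perfectoid space $S$, whose points may have characteristic $0$ or $p$, by Frobenius modules on $S^\flat\mathbin{\dot\times}\Spa(\Z_p)$. Dualizable groups correspond to minuscule shtukas, as predicted by Gerth, and every group is dualizable near the characteristic $p$ locus. The main ingredient is a Schwarz lemma that is uniform in families. Over $\Q_p$, we extend the classification by Hodge--Tate triples to all rigid spaces, reduced or not. Over good adic spaces of mixed characteristic, we show that the Dieudonn\'e functor stays fully faithful but that Gerth's description of its image fails.
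\end{abstract}

\maketitle

\section{Introduction}
Fix a prime $p$. The generic fiber of a $p$-divisible group over the ring of integers of a $p$-adic field is a rigid group on which multiplication by $p$ is finite, surjective and topologically nilpotent. Fargues \cite{Far19} took these properties as the definition of an analytic $p$-divisible group, and classified such groups over non-archimedean extensions of $\Q_p$. Scholze and Weinstein \cite{SW13} determined which of them have good reduction when the field is algebraically closed. Families were studied in \cite{Far22} and \cite{GvHH25}. Gerth \cite{Ger26} classified them over a large class of adic spaces over $\Q_p$ and identified the dualizable ones with minuscule shtukas. See \cite{NSZ26} for later work on abeloid varieties.

These classifications rest on the logarithm, which does not exist at points of characteristic $p$. Shtukas make sense over every perfectoid space, and Gerth predicted \cite[\S1.4]{Ger26} that his equivalence holds in that generality.

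We prove this prediction in a stronger form, with no dualizability hypothesis, see Theorem \ref{intro:main}. We then ask whether the base has to be perfectoid. In characteristic $0$ it can be any rigid space, see Theorem \ref{intro:rigid}. In mixed characteristic, Gerth's theorem for non-perfectoid bases becomes false, see Theorem \ref{intro:good}.

\subsection{Analytic $p$-divisible groups}
An analytic $p$-divisible group over $S$ is a smooth commutative $S$-group $\Gs$ on which $[p]$ is finite locally free, surjective and topologically nilpotent (Definition \ref{def:group}).

We first recall the known classification. A rigid or sousperfectoid space $S$ is called \emph{good} if $\Os_{S_{\et}}=\nu_*\Os_{S_v}$, where $\nu\colon S_v\to S_{\et}$ is the map of sites. For $S$ over $\Q_p$, a \emph{Hodge--Tate triple} $(\Lb,E,f)$ consists of a $\Z_p$-local system $\Lb$, a vector bundle $E$ on $S$, and a map
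\[ f\colon E\otimes\Os_{S_v}\to\Lb(-1)\otimes_{\Z_p}\Os_{S_v}.\]
By \cite[Thm.~1.1]{Ger26}, if $S$ is good and lives over $\Q_p$, then $\Gs\mapsto(T_p\Gs,\Lie\Gs,f_\Gs)$ is an equivalence between analytic $p$-divisible groups and Hodge--Tate triples. It commutes with base change. Its inverse is
\begin{equation}\label{eq:P}
P(\Lb,E,f)=E\times_{f,\ \Lb(-1)\otimes\G_a,\ \log}\big(\Lb(-1)\otimes\Gmh\big),
\end{equation}
where $\Gmh$ is the open unit disc around $1$ in $\G_m$.

For $S$ perfectoid, we call $\Gs$ \emph{dualizable} if no geometric fiber receives a non-zero homomorphism from $\G_a$. Over $\Q_p$ this is Gerth's condition that $f_\Gs$ be a locally direct summand. Our first result concerns good reduction.

\begin{thm}[Proposition \ref{prop:descent}, Corollary \ref{cor:local}, Theorem \ref{thm:dualizable}]\label{intro:reduction}
Analytic $p$-divisible groups form a $v$-stack on the category of all perfectoid spaces. Moreover:
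\begin{enumerate}
\item Every analytic $p$-divisible group over a perfectoid space $S$ is dualizable on an open neighborhood of the locus $V(p)\sub S$.
\item If $S=\Spa(R,R^+)$ is a product of points, the generic fiber functor is an equivalence from $p$-divisible groups over $R^\circ$ to dualizable analytic $p$-divisible groups over $S$.
\end{enumerate}
In particular, for a complete algebraically closed non-archimedean field $C$ of characteristic $p$,
\[\{p\text{-divisible groups over }\Os_C\}\xrightarrow{\ \cong\ }\{\text{all analytic }p\text{-divisible groups over }C\}.\]
\end{thm}

The last statement is the characteristic $p$ counterpart of \cite[Thm.~B]{SW13}. Scholze and Weinstein exhaust the identity component of $\Gs$ by closed balls, and then need to know that these balls do not grow without bound. They deduce this from the map $\Gs\to T_p\Gs(-1)\otimes\Gmh$, which is not available in characteristic $p$. We use instead that the derivative of $[p]$ at the origin is very small near $V(p)$. Together with the finiteness of $[p]$, this gives a Schwarz lemma: there is a radius $\eps$ such that every pointed map from a unit ball to a fiber of $\Gs$ sends the ball of radius $\eps$ into a fixed neighborhood of the origin (Theorem \ref{thm:schwarz}). The same $\eps$ works for all fibers near $V(p)$, of either characteristic. This uniformity lets us pass from points to families.

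\subsection{Dieudonn\'e theory}
Let $S$ be a perfectoid space. The space $\Ys_S=S^\flat\mathbin{\dot\times}\Spa(\Z_p)$ carries a Frobenius $\varphi$ and contains $S$ as a Cartier divisor. We identify the divisor $D=\varphi^{-1}(S)$ with $S$ through $\varphi$.

\begin{definition}\label{def:sheaf}
A \emph{Dieudonn\'e sheaf} over $S$ is an $\Os_{\Ys_S}$-module $\Ms$, finite locally free on a neighborhood of $\{p=0\}\sub\Ys_S$, together with an injection $\psi\colon\Ms\to\varphi^*\Ms$ whose cokernel is a vector bundle $E(\Ms)$ on $D$.
\end{definition}

The Dieudonn\'e sheaves with $\Ms$ a vector bundle are the minuscule shtukas of \cite[Def.~5.6]{Ger26} with leg $D$, where $\psi=\varphi_\Ms^{-1}$.

\begin{thm}[Theorems \ref{thm:dualizable} and \ref{thm:main}]\label{intro:main}
For every perfectoid space $S$ there is an equivalence, compatible with base change,
\[\{\text{analytic }p\text{-divisible groups over }S\}\xrightarrow{\ \cong\ }\{\text{Dieudonn\'e sheaves over }S\},\qquad\Gs\mapsto\Ms(\Gs).\]
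It restricts to an exact equivalence between dualizable groups and minuscule shtukas. For dualizable groups we have $E(\Ms(\Gs))=\Lie\Gs$, and the functor is compatible with Cartier duality and with Dieudonn\'e theory over integral perfectoid rings.
\end{thm}

For $S$ over $\Q_p$, Dieudonn\'e sheaves are equivalent to Hodge--Tate triples (Proposition \ref{prop:triples}). So the theorem extends the perfectoid cases of Theorems 1.1 and 1.8 of \cite{Ger26}, which we use in the proof. It identifies the stack of minuscule shtukas over $\Spd(\Z_p)$ with the moduli stack of dualizable analytic $p$-divisible groups. It also attaches a shtuka to any abelian scheme over a perfectoid ring, with no assumption on its reduction (Example \ref{ex:abelian}).

\subsection{Non-perfectoid bases}
In characteristic $0$, the goodness hypothesis in Gerth's classification can be dropped.

\begin{thm}[Theorem \ref{thm:rigid}]\label{intro:rigid}
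Let $S$ be any rigid space over a non-archimedean extension of $\Q_p$, or any sousperfectoid space over $\Q_p$. Analytic $p$-divisible groups over $S$ are equivalent to Hodge--Tate triples over $S$. In particular, deforming $\Gs$ along a nilpotent thickening of such rigid spaces is equivalent to deforming the vector bundle $\Lie\Gs$.
\end{thm}

This addresses the question on deformation theory in \cite[\S1.4]{Ger26}. Versions for group diamonds, which do not see nilpotents, are in \cite[Rem.~3.8]{Ger26} and \cite[\S4.2]{GvHH25}.

Over a good space over $\Q_p$, Gerth proves that the dualizable groups correspond to those minuscule shtukas for which $E(\Ms)$ and $E(\Ms^\vee\{1\})$ are \'etale vector bundles \cite[Thm.~1.8]{Ger26}. The natural common generalization of that theorem and ours would be the same statement for all good spaces over $\Z_p$. Only half of it is true.

\begin{thm}[Theorem \ref{thm:good}]\label{intro:good}
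Over a good sousperfectoid space over $\Z_p$, the Dieudonn\'e functor is fully faithful. There is such a space, regular and flat over $\Z_p$, carrying a minuscule shtuka $\Ms$ of rank $2$ for which $E(\Ms)$ and $E(\Ms^\vee\{1\})$ are free, but which comes from no analytic $p$-divisible group.
\end{thm}

\subsection{Limitations and generalizations}
We do not describe the essential image in Theorem \ref{intro:good}, and we do not classify analytic $p$-divisible groups over imperfect bases of characteristic $p$. A shtuka only depends on the diamond of the base, so such a classification needs further data.

\subsection{Plan of the paper}
Section \ref{sec:prelim} collects results on smooth spaces, products of points and shtukas. Section \ref{sec:groups} proves $v$-descent and studies generic fibers. Section \ref{sec:reduction} proves the Schwarz lemma and deduces good reduction near $V(p)$. The Dieudonn\'e equivalence is in Section \ref{sec:dieudonne}, and non-perfectoid bases are treated in Section \ref{sec:other}.

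\subsection*{Notations}
\begin{itemize}
\item Adic spaces are analytic and live over $\Z_p$. Perfectoid spaces need not live over a field. We write $S[1/p]$ for the complement of $V(p)$.
\item For $S=\Spa(R,R^+)$, we let $\varpi\in R^+$ be a pseudo-uniformizer. If $S$ is perfectoid, we take $\varpi=(\varpi^\flat)^\sharp$ with $\varpi^p\mid p$ in $R^+$.
\item $C$ denotes a complete algebraically closed non-archimedean field of residue characteristic $p$. A geometric point is a map $\Spa(C,C^+)\to S$. We write $Z_C$ for the fiber of $Z$ over $\Spa(C,\Os_C)$.
\item $\B^d$ is the closed unit ball, $\B^d(r)$ the closed ball of radius $r$, and $\D^d$ the open unit ball. A map is \emph{pointed} if it preserves the origins. We constantly use the \emph{Schwarz inequality}: a pointed map $\B^m_C\to\B^d_C$ has coefficients in $\Os_C$, so it sends $\B^m(r)$ into $\B^d(r)$.
\item $\BT(A)$ is the category of $p$-divisible groups over $A$.
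\end{itemize}

\section{Preliminaries}\label{sec:prelim}
\subsection{Smooth spaces}
We use smoothness in the sense of \cite[\S IV.4.1]{FS21}. A smooth space over a sousperfectoid space $S$ is locally \'etale over a ball, and is again sousperfectoid. By the Jacobian criterion proved there, a map of smooth $S$-spaces is smooth (resp.\ \'etale) if it induces a locally split injection (resp.\ an isomorphism) on differentials. So the zero locus of functions with independent differentials is smooth. Also, a map of smooth $S$-spaces that is an open immersion on geometric fibers is \'etale and injective on geometric points, hence an open immersion.

By \cite[Thm.~2.7.7]{KL15}, the finite locally free spaces over a sheafy affinoid $\Spa(A,A^+)$ are the spaces $\Spa(B,B^+)$ with $B$ finite projective over $A$ and $B^+$ the integral closure of $A^+$.

\begin{lemma}\label{lem:smooth}
Let $S=\Spa(R,R^+)$ be perfectoid and let $Z\to\B^d_S$ be finite locally free. If every point of $S$ lifts to a geometric point for which $Z_C$ is smooth, then $Z$ is smooth over $S$.
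\end{lemma}
\begin{proof}
Put $A=R\langle X\rangle$ and write $\Os(Z)=B=A[Y_1,\dots,Y_m]/J$ with $Y_j\in B^+$. Then $Z$ is the zero locus of $J$ in $\B^{d+m}_S$. Let $z\in Z$. Its support comes from a prime of $\Os(Z_C)$ for some smooth $Z_C$. The map $C\langle X\rangle\to\Os(Z_C)$ is a finite flat map of regular rings, so its fibers are complete intersections. Hence so is the fiber of $A\to B$ through $z$. As $B$ is flat and finitely presented over $A$, Nakayama's lemma shows that $J$ is generated by $m$ elements on a Zariski neighborhood of $z$. Their differentials are independent at $z$, because $Z_C$ is smooth of dimension $d$.
\end{proof}

Let $S'\to S$ be a $v$-cover of affinoid perfectoid spaces, with rings $R\to R'$, and put $R''=R'\widehat\otimes_RR'$. The complex $0\to R^+\to R'^+\to R''^+\to\cdots$ is exact in its first two terms and almost exact everywhere \cite[Thm.~8.7, Prop.~8.8]{Sch17}. The next proof follows that of \cite[Prop.~19.5.3]{SW20}.

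\begin{lemma}\label{lem:modules}
Finite projective $R\langle X\rangle$-modules are equivalent to finite projective $R'\langle X\rangle$-modules with a descent datum over $R''\langle X\rangle$.
\end{lemma}
\begin{proof}
Call these three rings $A,A',A''$. Then $A$ is the equalizer of $A'\rightrightarrows A''$, which gives full faithfulness. Let $M'$ carry a descent datum and let $M\sub M'$ be its invariants. The ring
\[\widetilde A=R\langle X^{1/p^\infty}\rangle=\widehat{\textstyle\bigoplus}_{\alpha}AX^\alpha,\qquad\alpha\in(\Z[1/p]\cap[0,1))^d,\]
is perfectoid. By $v$-descent of vector bundles \cite[Lemma~17.1.8]{SW20}, $M'\otimes_{A'}\widetilde A'$ descends to its invariants $\widetilde M=\widehat\bigoplus MX^\alpha$, which form a finite projective $\widetilde A$-module. The submodule generated by $M$ is dense, hence equal to $\widetilde M$. So finitely many elements of $M$ define a split surjection $\widetilde A^k\to\widetilde M$. Projecting a splitting to the component $\alpha=0$ splits $A^k\to M$. Thus $M$ is finite projective and $M\otimes_A\widetilde A=\widetilde M$. The map $M\otimes_AA'\to M'$ is a direct summand of an isomorphism, so it is one.
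\end{proof}

\subsection{Products of points}
A \emph{product of points} \cite[Def.~1.2]{Gle25} is a perfectoid space $\Spa(R,R^+)$ with $R^+=\prod_iC_i^+$ and $R=R^+[1/\varpi]$. We normalize the norms by $|\varpi|=1/2$ in each $C_i$. Then $R$ consists of the bounded families, $R^\circ=\prod_i\Os_{C_i}$, and the same holds for $R^\flat$. Every open cover of a product of points splits. If we choose a geometric point over each point of an affinoid perfectoid space, the resulting product of points is a $v$-cover of it.

Finite projective $R^\circ$-modules of constant rank are free. Hence $\BT(R^\circ)$ is the category of families $(G_i)$ of bounded height with $G_i\in\BT(\Os_{C_i})$. After a finite partition of the index set, we may always assume that heights and dimensions are constant.

\subsection{Shtukas}\label{sec:shtukas}
Let $S=\Spa(R,R^+)$ be perfectoid and let $\xi$ generate the kernel of $\theta\colon W(R^{\flat+})\to R^+$, so that $D=V(\varphi(\xi))$. For $k\in\Z$ put
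\[\Ys_k=\{|p|\le|[\varpi^\flat]|^{p^k}\}\sub\Ys_S.\]
These affinoids exhaust $\Ys_S$ and form a basis of neighborhoods of $\{p=0\}$. The Frobenius maps $\Ys_{k+1}$ isomorphically onto $\Ys_k$.

A \emph{minuscule shtuka} is a vector bundle $\Ms$ on $\Ys_S$ with maps $\psi\colon\Ms\to\varphi^*\Ms$ and $\chi\colon\varphi^*\Ms\to\Ms$ whose two composites are $\varphi(\xi)$. These form a $v$-stack of categories $\Sht$ \cite[Prop.~19.5.3]{SW20}. At each point of $D$, the ranks of $\psi$ and $\chi$ add up to the rank of $\Ms$, by the theory of elementary divisors over $B_{\mathrm{dR}}^+(C)$. (This ring is $W(C)$ in characteristic $p$.) By semicontinuity both ranks are locally constant. As $D$ is perfectoid, the cokernel of $\psi$ is then a vector bundle on $D$. So minuscule shtukas are exactly the locally free Dieudonn\'e sheaves.

By \cite[Thm.~17.5.2]{SW20} (see also \cite{Lau18}), $\BT(R^\circ)$ is equivalent to the category of finite projective $W(R^{\flat\circ})$-modules with such maps $\psi,\chi$, compatibly with base change. Restriction to $\Ys_S$ gives a functor
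\[\BT(R^\circ)\to\Sht(S),\qquad G\mapsto\Ms(G).\]
It satisfies $E(\Ms(G))=\Lie G\otimes R$ and $\Ms(G^D)=\Ms(G)^\vee\{1\}$, where $\{1\}$ denotes the twist by $\Ms(\mu_{p^\infty})$ \cite[\S4]{ALB23}.

The following result is known in several variants, see \cite[\S7]{GIZ23} and \cite[\S11]{Zha23}. We prove the form that we need.

\begin{proposition}\label{prop:BKF}
If $S$ is a product of points, then $\BT(R^\circ)\to\Sht(S)$ is an equivalence.
\end{proposition}
\begin{proof}
Over $\Spa(C,\Os_C)$, a shtuka extends functorially over the point $[\varpi^\flat]=0$, and then to a free $W(\Os_{C^\flat})$-module \cite[Thms.~13.2.1, 14.2.1]{SW20}. These two results involve only $C^\flat$, so they give the proposition for a single point of either characteristic. It therefore suffices to show that $\Sht(S)\to\prod_i\Sht(\Spa(C_i,\Os_{C_i}))$ is fully faithful.

Put $\rho_k=2^{-p^k}$. The ring $\Os(\Ys_k)$ consists of the series $b=\sum_{n\ge0}[a_n]p^n$ with $a_n\in R^\flat$ and $\|a_n\|\rho_k^n\to0$. Its norm is $\|b\|_k=\sup_n\|a_n\|\rho_k^n$ \cite[\S5]{KL15}. This description gives faithfulness. We have $\|b\|_{k+1}\le\|b\|_k$ and $\|\varphi(b)\|_{k+1}=\|b\|_k^p$. Over each $C_i$ the norms are multiplicative, and $\|\varphi(\xi)\|_k\ge\rho_k$.

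Let $g_i\colon\Ms_{C_i}\to\Ms'_{C_i}$ be morphisms. Write the sections of $\mathcal{H}om(\Ms,\Ms')$ on $\Ys_k$ as a direct summand of a free module. This gives norms on this module, on its restriction to $\Ys_{k+1}$, and on its Frobenius pullback. On $\Ys_{k+1}$ we have $\varphi(\xi)\,\varphi^*g_i=\psi'g_i\chi$. Hence
\[\rho_{k+1}\|g_i\|_k^p\le c\,\|g_i\|_k\]
with $c$ independent of $i$, and the $\|g_i\|_k$ are bounded. A bounded family of series has coefficients $a_n\in R^\flat$ with $\|a_n\|\rho_k^n$ bounded, so it converges on $\Ys_{k+1}$. As $k$ is arbitrary, the $g_i$ come from a map $\Ms\to\Ms'$. This map commutes with $\psi$ because it does so over each $C_i$.
\end{proof}

\section{Analytic $p$-divisible groups}\label{sec:groups}
\subsection{Definitions}
Let $S$ be a sousperfectoid space or a rigid space.

\begin{definition}\label{def:group}
An \emph{analytic $p$-divisible group} over $S$ is a smooth commutative $S$-group $\Gs$ such that $[p]\colon\Gs\to\Gs$ is finite locally free and surjective, and such that for every point $x\in|\Gs|$ over $s\in S$ the sequence $p^nx$ converges to $0_s$. The degree of $[p]$ is $p^h$, where $h$ is the \emph{height}.
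\end{definition}

Over $\Q_p$, finite locally free groups are \'etale. The last condition then says that $\Gs$ is the union of the preimages under $[p^n]$ of a small open subgroup of its Lie algebra. So we recover \cite[Def.~3.1]{Ger26}.

For $S=\Spa(R,R^+)$, a \emph{ball subgroup} is an open subgroup $U\cong\B^d_S$, with coordinates $X$ vanishing on the zero section, whose group law has coefficients in $R^+$ and is congruent to $X+Y$ modulo $\varpi$. The subgroups $U(\varpi^k)=\{|X|\le|\varpi|^k\}$ are again ball subgroups. They form a basis of neighborhoods of the zero section.

\begin{lemma}\label{lem:ball}
Locally on $S$, every smooth commutative $S$-group has a ball subgroup.
\end{lemma}
\begin{proof}
Locally, a neighborhood of the zero section has a pointed \'etale map to $\B^d_S$. As a diamond, the origin is the limit of the balls of radius $|\varpi|^k$. By \cite[Prop.~11.23, Lemma~15.6]{Sch17}, the zero section extends to a section over one of these balls, and this section is an open immersion. In the resulting coordinates, addition and inversion are convergent series $X+Y+\cdots$ and $-X+\cdots$. After rescaling by a large power of $\varpi$, all their non-linear coefficients lie in $\varpi R^+$.
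\end{proof}

Let $\Gs$ be analytic $p$-divisible with ball subgroup $U$. We put $U_n=[p^n]^{-1}(U)$. Then
\[\Gs=\bigcup_nU_n,\]
each $U_n$ is affinoid, and $\Os(U_n)$ is a finite projective $R\langle X\rangle$-module through $[p^n]$. If $S$ is perfectoid, then $\varpi\mid p$, so $[p]U\sub U(\varpi)$.

Recall that, for $S$ perfectoid, $\Gs$ is dualizable if $\Hom(\G_a,\Gs_C)=0$ for all geometric points. If $C$ has characteristic $p$, this group vanishes, since any such map lands in $\Gs_C[p]$. If $C$ has characteristic $0$, it is the kernel of $f_{\Gs_C}$. So the condition is $v$-local, and over $\Q_p$ it agrees with \cite[Def.~3.21]{Ger26}.

We will construct groups by means of the following lemma.

\begin{lemma}\label{lem:recognition}
Let $S$ be affinoid perfectoid. Let $U_0=\B^d_S,U_1,U_2,\dots$ be commutative affinoid $S$-groups, with homomorphisms $i_n\colon U_n\to U_{n+1}$ and $\pi_n\colon U_{n+1}\to U_n$ such that $i_n\pi_n=[p]$. Assume that each $\pi_0\cdots\pi_{n-1}\colon U_n\to U_0$ is finite locally free. Assume also that every point of $S$ lifts to a geometric point over which this tower comes from an analytic $p$-divisible group with a ball subgroup. Then $\Gs=\varinjlim U_n$ is an analytic $p$-divisible group, and $U_n=[p^n]^{-1}(U_0)$.
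\end{lemma}
\begin{proof}
The $U_n$ are smooth by Lemma \ref{lem:smooth}, and the $i_n$ are then open immersions. Every maximal ideal of $R\langle X\rangle$ is the support of a point of $U_0$. So the fiberwise flatness criterion over $R\langle X\rangle$ shows that $\pi_n$ is finite locally free. The surjectivity of $\pi_n$, the equality $[p]^{-1}(U_n)=U_{n+1}$ and the convergence of $p^nx$ can all be checked on fibers.
\end{proof}

\subsection{Descent}
\begin{proposition}\label{prop:descent}
Analytic $p$-divisible groups and their homomorphisms satisfy descent along $v$-covers of perfectoid spaces.
\end{proposition}
\begin{proof}
We may localize on the base and refine the cover. So let $S'\to S$ be a $v$-cover of affinoids, and assume that heights and dimensions are constant.

Let $g\colon\Gs_{S'}\to\Hs_{S'}$ be compatible with the descent data. Choose ball subgroups $U\sub\Gs$ and $V\sub\Hs$ with $g(U_{S'})\sub V_{S'}$. Then $g(U_{n,S'})\sub V_{n,S'}$. By Lemma \ref{lem:modules}, the corresponding ring map restricts on invariants to a map $\Os(V_n)\to\Os(U_n)$. It respects the rings $\Os^+$, because these are the integral closures of $R^+\langle X\rangle$. So $g$ descends uniquely.

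Now let $\Gs'$ be a group over $S'$ with a descent datum $\sigma$. Its Lie algebra descends to a vector bundle on $S$, which we may assume free. Choose a ball subgroup $U'$ with coordinates $X$ whose differentials at the origin are defined over $S$. Then $\sigma$ is a convergent series with linear term $X$. After rescaling by a power of $\varpi$ we have
\[\sigma=X+\varpi^mh,\qquad h\in(X)^2R''^+\langle X\rangle^d,\qquad m\ge3.\]
In particular $\sigma$ preserves $U'$. The cocycle condition says that $h$ is an additive cocycle modulo $\varpi^m$. By almost exactness, $\varpi h$ is the coboundary modulo $\varpi^m$ of some $h_1\in(X)^2R'^+[X]^d$. After the change of coordinates $X\mapsto X\pm\varpi^{m-1}h_1$, with the appropriate sign, we get $\sigma\equiv X$ modulo $\varpi^{2m-2}$. Since $2m-2>m$, the process converges to coordinates in which $\sigma=X$. So $U'$ descends to $U=\B^d_S$, and so does its group law.

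By Lemma \ref{lem:modules}, the finite locally free $U'$-spaces $U_n'$ descend to finite locally free $U$-spaces $U_n$. Their group laws and transition maps descend as in the second paragraph. We conclude by Lemma \ref{lem:recognition}.
\end{proof}

\subsection{Generic fibers}
For $G\in\BT(R^\circ)$ and a $\varpi$-adically complete $R^\circ$-algebra $A$, we put $G(A)=\varprojlim_mG(A/\varpi^m)$.

\begin{proposition}\label{prop:generic}
Let $S=\Spa(R,R^+)$ be perfectoid and let $G\in\BT(R^\circ)$ have free Lie algebra. The functor $\Spa(A,A^+)\mapsto G(A^\circ)$ on sousperfectoid affinoids over $S$ is represented by a dualizable analytic $p$-divisible group $G_\eta$. Its formation commutes with base change.
\end{proposition}
\begin{proof}
By \cite[II.3.3.18]{Mes72}, the formal completion of $G$ along the zero section is $\Spf R^\circ[[T]]$. The substitution $T=\varpi X$ defines a formal group scheme $\mathfrak U_0=\Spf R^\circ\langle X\rangle$ with a homomorphism to $G$. Its group law is $X+Y$ modulo $\varpi R^\circ$, and $\varpi R^\circ\sub R^+$. Put $\mathfrak U_n=\mathfrak U_0\times_{G,[p^n]}G$. This is a $G[p^n]$-torsor over $\mathfrak U_0$, so it is finite locally free. Inverting $\varpi$ gives groups $U_n$ that are finite locally free over $U_0=\B^d_S$. The transition maps are $i_n(u,x)=(pu,x)$ and $\pi_n(u,x)=(u,px)$.

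Over $\Os_C$ we have $G=G^0\times(\Q_p/\Z_p)^r$ with $G^0=\Spf\Os_C[[T]]$, and the tower is that of the analytic $p$-divisible group $\D^d\times(\Q_p/\Z_p)^r$. Note that $U_0$ is a ball subgroup with respect to $\varpi^{1/p}$. So Lemma \ref{lem:recognition} gives a group $G_\eta$. It is dualizable because maps $\G_a\to\D^d$ are constant.

As $A^\circ$ is integrally closed in $A$, the points of $U_n$ over $(A,A^+)$ are the $x\in G(A^\circ)$ such that $p^nx$ lies in the formal completion and has coordinates in $\varpi A^+$. Every $x\in G(A^\circ)$ is killed by a power of $p$ modulo $\varpi^2$, so it lies in some $U_n$.
\end{proof}

For the rest of this section, $S$ is a product of points. Every group over $S$ of constant dimension has a ball subgroup, because open covers of $S$ split.

\begin{lemma}\label{lem:extend}
Let $\Gs,\Hs$ be analytic $p$-divisible groups over $S$ with ball subgroups $U,V$. A family of homomorphisms $g_i\colon\Gs_{C_i}\to\Hs_{C_i}$ comes from at most one homomorphism $\Gs\to\Hs$. It does come from one if $g_i(U_{C_i})\sub V_{C_i}$ for all $i$.
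\end{lemma}
\begin{proof}
Write $\Os(U_n)$ as a direct summand of $R\langle X\rangle^N$. Then $\Os(U_n)$ injects into $\prod_i\Os(U_{n,C_i})$, and the same holds for $U_n\times U_n$. So identities between maps can be checked over the $C_i$. This gives uniqueness.

The ring $\Os(U_n)$ is uniform, since $U_n$ is sousperfectoid. So its spectral norm is equivalent to the norm induced from $R\langle X\rangle^N$. Each $\Os(U_{n,C_i})$ is a direct factor of $\Os(U_n)$, so the constants in this equivalence work for all $i$.

Let $b\in\Os(V_n)$. The functions $g_i^*b$ on $U_{n,C_i}$ have spectral norm at most that of $b$. So their coordinates assemble to elements of $R^\circ[[X]][1/\varpi]$, and these converge on $U(\varpi)$. We obtain a function on $[p^n]^{-1}(U(\varpi))$, which contains $U_{n-1}$. This defines a bounded $R$-algebra map $\Os(V_n)\to\Os(U_{n-1})$. By the Schwarz inequality, it sends the coordinates of $V$ to topologically nilpotent elements. Hence it defines a map $U_{n-1}\to V_n$. These maps are compatible and additive, as we may check over the $C_i$.
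\end{proof}

\begin{cor}\label{cor:ff}
For $\Gs$ over $S$ and $G\in\BT(R^\circ)$ we have $\Hom(\Gs,G_\eta)=\prod_i\Hom(\Gs_{C_i},G_{i,\eta})$. The functor $G\mapsto G_\eta$ is fully faithful on $\BT(R^\circ)$.
\end{cor}
\begin{proof}
A homomorphism $g_i$ maps the connected group $U_{C_i}$ into the identity component $\D^d$ of $G_{i,\eta}$. By the Schwarz inequality it maps $U(\varpi^2)_{C_i}$ into the ball subgroup $\{|T|\le|\varpi|^2\}$. So Lemma \ref{lem:extend} applies.

The second claim is thereby reduced to a single field $C$. There it holds because pointed maps $\D^d\to\D^{d'}$ are given by power series over $\Os_C$, and because $\Hom(\Q_p/\Z_p,G_\eta)=T_pG(\Os_C)$.
\end{proof}

\section{Good reduction near characteristic $p$}\label{sec:reduction}
In this section, $S$ is affinoid perfectoid and $\Gs$ is an analytic $p$-divisible group over $S$ of constant height and dimension $d$, with a ball subgroup $U$. We do not assume that $\Gs$ is dualizable. Our aim is the following theorem.

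\begin{thm}\label{thm:schwarz}
There is an integer $a\ge1$ with the following property. Let $\Spa(C,\Os_C)\to S$ be a geometric point, put $\eps=|\varpi|^a$, and assume that $|p|\le\eps^3$ in $C$.
\begin{enumerate}
\item Every pointed map $\B^m_C\to\Gs_C$ sends $\B^m(\eps)$ into $U_C$.
\item There are a complete algebraically closed extension $C^*$ of $C$ and $G\in\BT(\Os_{C^*})$ with $\Gs_{C^*}\cong G_\eta$.
\end{enumerate}
\end{thm}

\subsection{The uniform Schwarz lemma}
We need two lemmas, which hold at every geometric point. The first one defines $a$.

\begin{lemma}\label{lem:trap}
There is an integer $a\ge1$ such that the following holds at every geometric point. If $g\colon\B^m_C\to\Gs_C$ is pointed and $[p]\circ g$ lands in $U(\varpi^a)_C$, then $g$ lands in $U_C$.
\end{lemma}
\begin{proof}
The ideal of the zero section in $\Os(U_1)$ is finitely generated, because $\Os(U_1)$ is finite over $R\langle X\rangle$. Choose generators $b_j\in\Os^+(U_1)$. The rational subsets $\{|b_j|\le|\varpi|^k\text{ for all }j\}$ intersect in the zero section. By compactness of the constructible topology, one of them lies in $U$. Fix such a $k\geq 1$, let $N$ be the degree of $[p]$, and put $a=kN$.

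The map $g$ lands in $U_{1,C}$. Let $Q(X;Y)$ be the characteristic polynomial of $b=b_j$ for the map $[p]\colon U_{1,C}\to U_C$. Its roots at any point are values of $b$, so $Q\in\Os_C\langle X\rangle[Y]$. We have $Q([p]g;b\circ g)=0$. So, for the Gauss norm on $\B^m_C$,
\[\|Q(0;b\circ g)\|\le|\varpi|^a.\]
Write $Q(0;Y)=\prod_{l=1}^N(Y-c_l)$ with $c_l\in C$. As $b\circ g$ has no constant term, $\|b\circ g-c_l\|\ge\|b\circ g\|$. The Gauss norm is multiplicative, so $\|b\circ g\|^N\le|\varpi|^{kN}$. Hence $g$ lands in $U_C$.
\end{proof}

Fix a geometric point, and let $Z_n$ be the identity component of $U_{n,C}$. The second lemma is proved in characteristic $0$ in \cite[\S5.2]{SW13}. We repeat the argument to show that the characteristic plays no role.

\begin{lemma}\label{lem:components}
There are pointed isomorphisms $Z_n\cong\B^d_C$. For each $n$ there is $r<1$ with $Z_n\sub Z_{n+1}(r)$.
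\end{lemma}
\begin{proof}
Since $Z_n$ is reduced and $C$ is algebraically closed, $\Os^\circ(Z_n)$ is topologically of finite type over $\Os_C$ and has reduced special fiber $\overline Z_n$ \cite[\S6.4.3]{BGR84}. Its formation commutes with products. So $\overline Z_n$ is a smooth connected commutative affine group of dimension $d$. The finite map $[p^n]\colon Z_n\to U_C$ induces a finite homomorphism $\overline Z_n\to\overline U_C=\G_a^d$ \cite[\S6.3.5]{BGR84}. Hence $\overline Z_n$ is unipotent, and so it is an affine space. Lifting coordinates gives a map $\Os_C\langle T\rangle\to\Os^\circ(Z_n)$. It is bijective on special fibers, hence bijective.

The composite $\overline Z_n\to\overline Z_{n+1}\to\G_a^d$ is $[p]\circ[p^n]$, which is zero. The second map is finite, so the first is zero. This gives the last claim.
\end{proof}

Let $\Lambda_n\sub\Lie\Gs_C$ be the $\Os_C$-lattice defined by the coordinates of $Z_n$. By the Schwarz inequality, $\Lambda_n\sub\Lambda_{n+1}$.

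\begin{proof}[Proof of Theorem \ref{thm:schwarz}(1)]
Take $a$ from Lemma \ref{lem:trap}. A pointed map from a ball lands in some $Z_n$. So it suffices to show that
\begin{equation}\label{eq:induction}
Z_n(\eps)\sub U_C\qquad\text{for all }n.
\end{equation}
This is clear for $n=0$. Assume it for $n$. By the Schwarz inequality,
\begin{equation}\label{eq:square}
Z_n(\eps^2)\sub U_C(\eps).
\end{equation}
Consider $\pi=[p]\colon Z_{n+1}\to Z_n$, a pointed map of unit balls. It sends $Z_{n+1}(\eps^2)$ into $Z_n(\eps^2)$. By \eqref{eq:square} and Lemma \ref{lem:trap}, we get $Z_{n+1}(\eps^2)\sub U_C\sub Z_n$. On tangent spaces this says $\varpi^{2a}\Lambda_{n+1}\sub\Lambda_n$.

The derivative of $\pi$ is multiplication by $p$ on $\Lie\Gs_C$. So the linear coefficients of $\pi$ have absolute value at most $|p|/\eps^2\le\eps$. The other coefficients lie in $\Os_C$. It follows that
\[\pi\big(Z_{n+1}(\eps)\big)\sub Z_n(\eps^2).\]
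Applying \eqref{eq:square} and Lemma \ref{lem:trap} once more gives $Z_{n+1}(\eps)\sub U_C$.
\end{proof}

\subsection{Good reduction}
\begin{proof}[Proof of Theorem \ref{thm:schwarz}(2)]
The identity component of $\Gs_C$ is $\Gs^0=\bigcup_nZ_n$. The maps $[p]\colon Z_{n+1}\to Z_n$ are finite locally free and surjective, so $\Gs^0(C)$ is divisible. The component group is divisible and $p$-power torsion, with finite $p$-torsion. Hence $\Gs_C=\Gs^0\times(\Q_p/\Z_p)^r$, and we may assume that $\Gs_C=\Gs^0$.

We first identify $\Gs^0$ with an open ball. Let $F_n$ be the group law of $Z_n$, and let $\iota_{mn}\colon Z_n\to Z_m$ be the inclusion for $m\ge n$. These are power series over $\Os_C$. Fix a non-principal ultrafilter on $\mathbb N$. Let $C^*$ be the ring of bounded sequences in $C$ modulo those tending to $0$ along the ultrafilter. It is a complete algebraically closed extension of $C$. Taken coefficient by coefficient, the sequences $(F_m)_m$ and $(\iota_{mn})_m$ define a formal group law $F$ over $\Os_{C^*}$ and homomorphisms
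\[\iota_n\colon F_n\to F,\qquad\iota_n=\iota_{n+1}\circ\iota_{n+1,n}.\]
By the last claim of Lemma \ref{lem:components}, $\iota_n$ converges on $Z_{n,C^*}$ and takes values in $\D^d$. We obtain a homomorphism $\iota\colon\Gs^0_{C^*}\to(\D^d,F)$.

By \eqref{eq:induction}, the increasing lattices $\Lambda_n$ all lie in $\varpi^{-a}\Lambda_0$. So their volumes converge to a finite limit, and therefore
\[\delta_n:=|\det d\iota_n(0)|\longrightarrow1.\]
Put $J=d\iota_n(0)$ and $e=\det J$. We can write $\iota_n(eT)=eJ\,(T+g(T))$ with $g\in(T)^2\Os_{C^*}[[T]]^d$, because $e\,J^{-1}$ is integral. The map $T+g(T)$ is an automorphism of $\D^d$. So $\iota_n$ is an open immersion on the open ball of radius $\delta_n$, and its image contains the open ball of radius $\delta_n^2$. Each $Z_k$ lies in $Z_n(r)$ for a fixed $r<1$ and all $n>k$, and $r<\delta_n$ for large $n$. Hence $\iota$ is an open immersion on each $Z_{k,C^*}$. It is also surjective, so it is an isomorphism.

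It remains to see that $F$ is $p$-divisible (in characteristic $0$ compare \cite[Thm.~6.1]{Far19}). The map $[p]\colon\D^d\to\D^d$ is finite locally free, say of degree $N$. The characteristic polynomial of a coordinate $T_j$ gives a relation
\[T_j^N+\sum_{l=1}^Nc_l([p]T)\,T_j^{N-l}=0.\]
The functions $c_l$ have absolute value $<1$ at every $C^*$-point. So $c_l\in\Os_{C^*}[[T]]$ and $|c_l(0)|<1$. Therefore, over each $\Os_{C^*}/\varpi^m$, every $T_j$ is nilpotent modulo the components of $[p]T$. Thus $[p]$ is an isogeny of $F$, and $F$ is the formal group of a connected $p$-divisible group, see \cite[Ch.~5]{Zin84} and \cite[II.4.5]{Mes72}.
\end{proof}

We now use the uniformity of $a$ to pass to families.

\begin{cor}\label{cor:local}
The open neighborhood $S_1=\{|p|\le|\varpi|^{3a}\}$ of $V(p)$ has a $v$-cover by a product of points $S'=\Spa(R',R'^+)$ such that $\Gs_{S'}\cong G_\eta$ for some $G\in\BT(R'^\circ)$. In particular, $\Gs$ is dualizable over $S_1$.
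\end{cor}
\begin{proof}
By Theorem \ref{thm:schwarz}(2), over each point of $S_1$ we can choose a geometric point $(C_i,C_i^+)$ with an isomorphism $g_i\colon\Gs_{C_i}\to G_{i,\eta}$. Let $S'$ be their product, and put $G=(G_i)$. By Corollary \ref{cor:ff}, the $g_i$ come from a map $\Gs_{S'}\to G_\eta$. Let $V$ be a ball subgroup of $G_\eta$. By Theorem \ref{thm:schwarz}(1), each $g_i^{-1}$ sends $V(\varpi^a)_{C_i}$ into $U_{C_i}$. So the $g_i^{-1}$ come from a map $G_\eta\to\Gs_{S'}$, by Lemma \ref{lem:extend}. The two maps are mutually inverse, by the uniqueness in that lemma.
\end{proof}

\section{Dieudonn\'e theory}\label{sec:dieudonne}
We treat dualizable groups first. The general case then follows by gluing.

\subsection{Dualizable groups and local shtukas}
Let $\Ns$ be the $v$-stack of categories of dualizable analytic $p$-divisible groups.

\begin{thm}\label{thm:dualizable}
There is an equivalence of $v$-stacks $\Ms\colon\Ns\to\Sht$ with $\Ms(G_\eta)=\Ms(G)$, naturally in $R$ and in $G\in\BT(R^\circ)$. It has the following properties.
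\begin{enumerate}
\item Over $\Q_p$, it is the equivalence of \cite[Thm.~1.6]{Ger26}.
\item For a product of points $S$, the functor $\BT(R^\circ)\to\Ns(S)$ is an equivalence.
\item We have $E(\Ms(\Gs))=\Lie\Gs$. There is a duality $\Gs\mapsto\Gs^D$ on $\Ns$ with $(G_\eta)^D=(G^D)_\eta$, and $\Ms(\Gs^D)=\Ms(\Gs)^\vee\{1\}$.
\item A complex $\Gs_1\to\Gs_2\to\Gs_3$ is short exact, meaning that it is so on Lie algebras and on $p$-torsion subgroups, if and only if the complex $\Ms(\Gs_\bullet)$ is short exact.
\end{enumerate}
\end{thm}
\begin{proof}
Products of points form a basis of the $v$-topology. So Propositions \ref{prop:BKF}, \ref{prop:descent} and \ref{prop:generic} give a morphism of $v$-stacks $\Phi\colon\Sht\to\Ns$ with $\Phi(\Ms(G))=G_\eta$. It is fully faithful by Corollary \ref{cor:ff}. Hence essential surjectivity can be checked $v$-locally. Near $V(p)$ it is Corollary \ref{cor:local}.

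Over $\Q_p$, \cite[Thm.~1.6]{Ger26} gives an equivalence $\Ns\to\Sht$. By \cite[Prop.~5.35]{Ger26} it sends $G_\eta$ to $\Ms(G)$. (That proposition takes $R^+=R^\circ$, but vector bundles and local systems do not depend on $R^+$.) The comparison isomorphism induces the identity on Tate modules, so it commutes with base change. Thus $\Phi$ is inverse to Gerth's equivalence over $\Q_p$. It follows that $\Phi$ is an equivalence everywhere, and we let $\Ms$ be its inverse. This proves (1), and (2) follows from Proposition \ref{prop:BKF}. By (2), claim (3) follows by descent from the corresponding facts for $\BT(R^\circ)$, recalled in \S\ref{sec:shtukas}.

Both conditions in (4) can be checked at geometric points of $S$. The fiber of $\Ms(\Gs_C)$ at $p=0$ is $\Gs[p](C)\otimes C^\flat$ if $C$ has characteristic $0$, and it is the Dieudonn\'e module of $\Gs_C[p]$ otherwise. So $\Gs_\bullet[p]$ is exact if and only if $\Ms_\bullet$ is exact on some $\Ys_k$. Consider the sequence
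\[0\to\Ms_\bullet\to\varphi^*\Ms_\bullet\to\Lie\Gs_\bullet\to0.\]
If $\Ms_\bullet$ is exact, then so is $\Lie\Gs_\bullet$. Conversely, if $\Lie\Gs_\bullet$ is exact, then the exactness of $\Ms_\bullet$ passes from $\Ys_k$ to $\varphi(\Ys_k)=\Ys_{k-1}$, hence to all of $\Ys_S$.
\end{proof}

\begin{example}\label{ex:abelian}
Let $A$ be an abelian scheme over a perfectoid Tate ring $R$. The points of $A^{\mathrm{an}}$ with $p^nx\to0$ form an open subgroup $A\langle p^\infty\rangle$, by Lemma \ref{lem:ball}. It equals its own preimage under $[p]$, so it is analytic $p$-divisible. It is dualizable, by \cite[Cor.~4.20]{Ger26} applied at the points of characteristic $0$. So $A$ has a minuscule shtuka $\Ms(A\langle p^\infty\rangle)$. Over $\Q_p$, this assignment is the Hodge--Tate period map \cite[\S7.2]{Ger26}, which we have thus extended over $\Spd(\Z_p)$. For Shimura varieties of abelian type, Mao and Wu \cite[Cor.~B]{MW26} construct a shtuka on the bad reduction locus by logarithmic methods. We have not compared the two constructions.
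\end{example}

\begin{remark}
Good reduction does not hold quasi-pro-\'etale locally, which answers the first question of \cite[Rem.~3.33]{Ger26}. Let $C/\Q_p$, let $\Pi=\mathbb N\cup\{\infty\}$, and let $S=\underline\Pi\times\Spa(C,\Os_C)$. Choose $x_n\in\mathbb P^1(C)\setminus\mathbb P^1(\Q_p)$ converging to $x_\infty\in\mathbb P^1(\Q_p)$. This defines a line in $\Z_p^2\otimes\Os_S$, hence a dualizable group of height $2$. Its fibers have supersingular reduction at each $n$ and ordinary reduction at $\infty$. A quasi-pro-\'etale cover of $S$ is refined by one given by a surjection of profinite sets $\Pi'\to\Pi$. For a $p$-divisible group $G$ over $C^0(\Pi',\Os_C)$, the group $G[p]$ modulo $p$ is locally constant on $\Pi'$. So good reduction would make the preimage of $\mathbb N$ closed in $\Pi'$, and $\mathbb N$ would be compact.
\end{remark}

\subsection{Arbitrary groups and Dieudonn\'e sheaves}
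\begin{thm}\label{thm:main}
For every perfectoid space $S$, the functor of Theorem \ref{thm:dualizable} extends to an equivalence between analytic $p$-divisible groups over $S$ and Dieudonn\'e sheaves over $S$, compatible with base change. A group $\Gs$ is dualizable if and only if $\Ms(\Gs)$ is a vector bundle.
\end{thm}

We begin with characteristic $0$. The pullback used in the next proof is the one that defines the sheaf $\mathcal E(\Gs)$ in \cite[Thm.~5.11]{Ger26}.

\begin{proposition}\label{prop:triples}
If $S$ is perfectoid over $\Q_p$, then Dieudonn\'e sheaves over $S$ are equivalent to Hodge--Tate triples $(\Lb,E,f)$, compatibly with base change. The sheaf is a vector bundle if and only if $f$ is a locally direct summand. In that case it is the shtuka attached to the triple in \cite[Thm.~1.6]{Ger26}.
\end{proposition}
\begin{proof}
We may assume that $S$ is affinoid. The divisors $\varphi^n(S)$ for $n\ge-1$ are disjoint and locally finite, and they avoid $\Ys_k$ for $k\gg0$. So $\psi$ is an isomorphism on such a $\Ys_k$. By \cite[Thm.~8.5.3]{KL15}, for $k\gg0$ there is a functorial Frobenius-equivariant isomorphism $\iota\colon\Lb\otimes\Os\to\Ms$ on $\Ys_k$, for a $\Z_p$-local system $\Lb$.

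The rule $\varphi^*\iota=\psi\circ\iota$ extends $\iota$ uniquely to all of $\Ys_S$. The extension is an isomorphism away from the divisors $\varphi^n(S)$ with $n\ge0$. Near the divisor $i\colon S\to\Ys_S$ it fits into an exact sequence
\begin{equation}\label{eq:ext}
0\to\Lb\otimes\Os\to\Ms\to i_*E\to0,\qquad E=E(\Ms),
\end{equation}
and near $\varphi^n(S)$ it fits into the translate of this sequence. Conversely, given such an extension, we can glue its translates to $\Lb\otimes\Os$ and get a Dieudonn\'e sheaf.

Let $I$ be the ideal of $S$ in $\Ys_S$. It is invertible, and $I/I^2=\Os_S(1)$. So $\mathcal{H}om(i_*E,\Lb\otimes\Os)=0$ and
\[\mathcal{E}xt^1(i_*E,\Lb\otimes\Os)=i_*\mathcal{H}om(E,\Lb(-1)\otimes\Os_S).\]
Hence \eqref{eq:ext} is uniquely isomorphic to the pullback of
\[0\to\Lb\otimes\Os\to\Lb\otimes I^{-1}\to i_*(\Lb(-1)\otimes\Os_S)\to0\]
along a unique map $f\colon E\to\Lb(-1)\otimes\Os_S$. Moreover, maps of such extensions are the same as maps of triples. This description commutes with base change.

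If $f$ is a locally direct summand, then $\Ms$ is locally free, and it is Gerth's shtuka by the construction in \cite[Prop.~5.7, Thm.~5.11]{Ger26}. Conversely, over a geometric point the kernel of $f$ is torsion in $\Ms$. So if $\Ms$ is a vector bundle, then $f$ is injective on all fibers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that every Dieudonn\'e sheaf is a vector bundle over a neighborhood of $V(p)\sub S$. Let $S$ be affinoid, and choose $k$ such that $\Ms$ is locally free on $\Ys_k$. Replace $S$ by $\{|p|\le|\varpi|^{p^k}\}$, so that the divisor $S$ lies in $\Ys_k$. Let $j\le k$ and $y\in\Ys_{j-1}\setminus\Ys_j$. Then $\varphi^{-1}(y)$ lies in $\Ys_j\setminus D$, and $\psi$ is an isomorphism near this point. By descending induction on $j$, $\Ms$ is locally free on every $\Ys_j$.

Now let $W\sub S$ be an open neighborhood of $V(p)$. Over $W$, Theorem \ref{thm:dualizable} identifies dualizable groups with locally free Dieudonn\'e sheaves. Over $S[1/p]$, \cite[Thm.~1.1]{Ger26} and Proposition \ref{prop:triples} identify all groups with all Dieudonn\'e sheaves, and the dualizable groups correspond to the locally free sheaves. The two equivalences agree on $W[1/p]$, by Theorem \ref{thm:dualizable}(1). Gluing them identifies the groups over $S$ that are dualizable over $W$ with the sheaves that are locally free over $W$.

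These equivalences are compatible with shrinking $W$ and with base change. By Corollary \ref{cor:local} and the first paragraph, every object on either side occurs for some $W$.
\end{proof}

\section{Non-perfectoid bases}\label{sec:other}
\subsection{Characteristic zero}
\begin{thm}\label{thm:rigid}
Let $S$ be a rigid space over a non-archimedean extension of $\Q_p$, or a sousperfectoid space over $\Q_p$. Then $\Gs\mapsto(T_p\Gs,\Lie\Gs,f_\Gs)$ is an equivalence between analytic $p$-divisible groups and Hodge--Tate triples over $S$.
\end{thm}
A nilpotent thickening does not change $S_v$, so this implies the statement on deformations in Theorem \ref{intro:rigid}.
\begin{proof}
Let $\ga$ be the vector group attached to $\Lie\Gs$. There is a functorial \'etale homomorphism $\log\colon\Gs\to\ga$ whose derivative is the identity \cite[Prop.~2.17]{Ger26}. This result of Heuer does not require $S$ to be good. Applying \cite[Thm.~1.1]{Ger26} over all perfectoid spaces $T\to S$, we obtain the map $f_\Gs$ and a functorial isomorphism $\Gs^\diamondsuit\cong P(T_p\Gs,\Lie\Gs,f_\Gs)$ over $\ga^\diamondsuit$, with $P$ as in \eqref{eq:P}. We will use that, for every analytic adic space $Y$ over $\Z_p$, \'etale (resp.\ finite \'etale) spaces over $Y$ and over $Y^\diamondsuit$ are equivalent \cite[Lemma~15.6]{Sch17}.

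A homomorphism $\Gs\to\Gs'$ is the same as a linear map $\alpha\colon\ga\to\ga'$ together with a homomorphism $\Gs\to\ga\times_{\ga'}\Gs'$ of groups \'etale over $\ga$. The latter can be given on diamonds, hence $v$-locally on $S$. By the perfectoid case it amounts to a map $T_p\Gs\to T_p\Gs'$ compatible with $\alpha$, $f_\Gs$ and $f_{\Gs'}$. This proves full faithfulness.

Let $(\Lb,E,f)$ be a triple. The map $P(\Lb,E,f)\to E^\diamondsuit$ is separated and \'etale, since this holds $v$-locally on $S$ \cite[Prop.~10.11]{Sch17}. So $P(\Lb,E,f)=\Gs^\diamondsuit$ for an adic space $\Gs$ \'etale over $E$. Addition is a map from $\Gs\times_S\Gs$ to the pullback of $\Gs$ along $E\times_SE\to E$. Both are \'etale over $E\times_SE$, so addition is defined on the adic spaces. The unit, the inverse and the group axioms are handled in the same way. The map $[p]$ lies over an automorphism of $E$, so it is \'etale. It is finite and surjective because this holds $v$-locally on $S$. The convergence of $p^nx$ is checked on fibers. So $\Gs$ is analytic $p$-divisible with Lie algebra $E$. The map $\Gs\to E$ is its logarithm, by functoriality. By the perfectoid case, its triple is the given one.
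\end{proof}

\subsection{Mixed characteristic}
For an adic space $S$, a Dieudonn\'e sheaf (resp.\ a shtuka) over $S$ means a compatible family of such objects over all perfectoid spaces $T\to S$. An analytic $p$-divisible group $\Gs$ over $S$ defines the family $\Ms(\Gs)=(\Ms(\Gs_T))_T$.

\begin{thm}\label{thm:good}
\leavevmode
\begin{enumerate}
\item If $S$ is a good sousperfectoid space over $\Z_p$, then $\Gs\mapsto\Ms(\Gs)$ is fully faithful.
\item Let $A^+=\Z_p[[t]]\langle p/t\rangle$ and $A=A^+[1/t]$. Then $S=\Spa(A,A^+)$ is good and sousperfectoid. It carries a minuscule shtuka $\Ms$ of rank $2$, with $E(\Ms)$ and $E(\Ms^\vee\{1\})$ free, that is not of the form $\Ms(\Gs)$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), let $S=\Spa(R,R^+)$. A compatible family of elements of the rings $\Os(T)\langle X\rangle$ has coefficients in $R$, because $S$ is good. These coefficients tend to $0$, because $R$ is uniform and its spectral norm can be computed on a $v$-cover. So $R\langle X\rangle=\varprojlim_T\Os(T)\langle X\rangle$. The descent of homomorphisms in Proposition \ref{prop:descent} used only this equality. Hence $\Hom(\Gs,\Hs)=\varprojlim_T\Hom(\Gs_T,\Hs_T)$, and Theorem \ref{thm:main} gives (1).

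We turn to (2). The ring $A$ is a regular domain with $A/p=\mathbb F_p((t))$. Adjoining all $p$-power roots of $p$ and $t$ shows that it is sousperfectoid. Let $W\to S$ be an \'etale affinoid, and let $g\in\Os_{S_v}(W)$. Up to a power of $t$, we may assume that $|g|\le1$. The restriction of $g$ to the smooth rigid space $W[1/p]$ is analytic, as smooth rigid spaces are good. On a normal pseudorigid space, sections of $\Os^+$ extend over nowhere dense Zariski closed subsets \cite[Thm.~1]{Lou17}. So this restriction extends to an analytic function on $W$. The extension equals $g$ by continuity, since $W[1/p]$ is dense. Thus $S$ is good.

Next we construct a dualizable group $\Ks$ over every perfectoid space $T$, compatibly with base change. In characteristic $0$ it is the Kummer extension attached to $p$. Locally for the $v$-topology on $T=\Spa(R,R^+)$, there is $q\in R^{\flat+}$ with $q^\sharp=p$. Then $p-[q]$ generates the kernel of $\theta$. For a second choice $q'$, there is a unique unit $w\in W(R^{\flat+})$ with
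\[p-[q']=w\,(p-[q]).\]
Its reduction $u\in R^{\flat+}$ satisfies $q'=uq$, and the elements $u$ form a cocycle. We have $u^\sharp=1$. Indeed, at points of characteristic $0$ this follows from $u^\sharp p=p$, and at points of characteristic $p$ we have $q=q'=0$ and $w=1$. So $u$ defines a homomorphism $\Q_p/\Z_p\to\mu_{p^\infty}$, written $\alpha\mapsto(u^\alpha)^\sharp$.

Attach to each $q$ a copy of $\Gmh\times\Q_p/\Z_p$ with coordinates $(x,\alpha)$, and glue these copies by $x=(u^\alpha)^\sharp x'$. By Proposition \ref{prop:descent} this defines $\Ks$. The gluing maps are the identity on $\Gmh$, and their Cartier duals have the same shape. So $\Lie\Ks$ and $\Lie\Ks^D$ are free. By Theorem \ref{thm:dualizable}, $\Ms=\Ms(\Ks)$ is a minuscule shtuka of rank $2$ over $S$ with $E(\Ms)$ and $E(\Ms^\vee\{1\})$ free.

Suppose that $\Ms=\Ms(\Gs)$, so that $\Gs_T=\Ks_T$ compatibly for all $T\to S$. Then $B=\Os(\Gs[p])$ is a finite projective $A$-algebra with $B\otimes_A\Os_T=\Os(\Ks_T[p])$. The component $\alpha=1/p$ of $\Ks[p]$ has coordinate ring $\bigoplus_{j=0}^{p-1}\Os_T\,x^j$ with $x^p=1$. The following are independent of $q$: the idempotent $e$ of this component, the projector onto the line $\Os_T\,x$, and the section
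\[y=(q^{1/p})^\sharp\,x.\]
As $S$ is good, all three are defined over $A$. We obtain an invertible $A$-submodule $L\sub B$ and an element $y\in L$, such that multiplication gives an isomorphism $L^{\otimes p}\cong Ae$ and $y^p=pe$. Hence $p$ is a unit times a $p$th power in the local ring $A_{(p)}$. This is impossible, because $A_{(p)}$ is a discrete valuation ring with uniformizer $p$.
\end{proof}

\end{document}
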